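# ENDOMORPHISMS OF THE WEYL ALGEBRA AND OF ITS SEMI-CLASSICAL LIMIT

Claude

*Autonomous unpublished manuscript*

**Abstract.** A symplectic variety and its quantization are expected to have the same automorphisms. We prove that this correspondence breaks down for endomorphisms, already on affine space. For every $n\ge2$ we construct polynomial symplectic maps of $\mathbb A^{2n}$, of degree $3$ and of every degree at least $8$, that do not come from endomorphisms of the Weyl algebra. Thus the homomorphism of Tsuchimoto and Belov-Kanel–Kontsevich is not surjective. The obstruction survives Morita equivalence, and the graphs of these maps are not arithmetic supports of holonomic modules of multiplicity one. The main step is that $[P,Q]=1$ has no solution in ordinary differential operators with algebraic coefficients and coprime orders at least $2$.

## 1. Introduction

A filtered algebra and its semi-classical limit often have the same symmetries. Castellan [Ca] proved this for Kleinian singularities of types $\mathbf A$ and $\mathbf D$, by matching the isomorphisms between quantizations with the Poisson isomorphisms between deformations. He asked how far the phenomenon extends. For generalized Weyl algebras, Cho and Oh [CO] obtained a correspondence of this kind for endomorphisms.

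The basic case is affine space. Let $A_n=\mathbb C\langle x_i,\partial_i\rangle$ be the Weyl algebra, and let $\mathcal P_n=\mathbb C[x_i,\xi_i]$ carry the standard Poisson bracket.

**Conjecture 1** ([BK1]). *The groups $\operatorname{Aut}(A_n)$ and $\operatorname{PAut}(\mathcal P_n)$ are isomorphic.*

The candidate isomorphism is defined on all endomorphisms. Reducing modulo large primes and restricting to the centre gives a homomorphism of monoids [Ts, BK2]
$$\Phi:\operatorname{End}(A_n)\longrightarrow\operatorname{PEnd}(\mathcal P_n),$$
which we recall in Section 4.2. It underlies the stable equivalence of the Jacobian and Dixmier conjectures. Kanel-Belov, Elishev and Yu [KEY] have announced that $\Phi$ is bijective on automorphisms, and they point out that their argument needs invertibility. Dodd [Do] approaches Conjecture 1 by quantizing the graph of a symplectic map, which makes sense for endomorphisms too.

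No non-invertible endomorphism was known until Alpöge's counterexample to the Jacobian conjecture in dimension three (see [KF]). The cotangent lift of such a map acts on differential operators, so it lies in the image of $\Phi$. Long [Lo] then found a non-invertible Poisson endomorphism of $\mathcal P_2$. The following question therefore has real content.

**Question 2.** *Is $\Phi$ an isomorphism of monoids?*

We show that the answer is no. We filter $A_n$ by the order of differential operators, and $\mathcal P_n$ by the degree in the $\xi_i$. In both cases we write $\operatorname{ord}$ for the degree and $\sigma$ for the principal symbol. They extend multiplicatively to the skew field $\operatorname{Frac}A_n$. We say that $\theta:A_n\to\operatorname{Frac}A_n$ *has the symbols of* $\varphi\in\operatorname{PEnd}(\mathcal P_n)$ if, for all $i$,
$$\sigma(\theta(x_i))=\sigma(\varphi(x_i)),\qquad \sigma(\theta(\partial_i))=\sigma(\varphi(\xi_i)).$$
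For a nonzero left ideal $M\subset A_n$, put $\mathcal E(M)=\{f\in\operatorname{Frac}A_n: Mf\subset M\}$. Every domain Morita equivalent to $A_n$ is of this form.

**Theorem A.** *Let $n\geq2$, and let $d=3$ or $d\ge8$. There is a Poisson endomorphism $\varphi$ of $\mathcal P_n$, with rational coefficients and generically $d$-to-one, such that:*

1. *no endomorphism of $A_n$ has the symbols of $\varphi$;*
2. *more generally, no homomorphism $A_n\to\mathcal E(M)$ has the symbols of $\varphi$;*
3. *$\varphi$ is not in the image of $\Phi$.*

*In particular, $\Phi$ is injective but not surjective for every $n\ge2$.*

The same obstruction appears on an isolated symplectic quotient singularity (Corollary 4.4). It comes from the following theorem.

**Theorem B.** *Let $K$ be an algebraically closed field of characteristic zero and $F$ a finite extension of $K(x)$. If $P,Q\in F[\partial_x]$ have coprime orders, both at least $2$, then $[P,Q]\notin K^\times$.*

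The Poisson analogue is false, as the examples of Section 2 show. The equation $[P,Q]=1$ is Douglas's string equation [Dg]. For orders $2$ and $3$ it is the first Painlevé equation, and Theorem B is then the classical fact that this equation has no algebraic solution. In general, the absence of branch points is the Painlevé property that one expects from isomonodromic deformations [Mo]. Our proof is algebraic. It combines leading forms, as used by Dixmier [Di], with a homological version of Kovalevskaya's analysis of resonances.

Theorem A also has a consequence for the quantization of Lagrangian subvarieties.

**Theorem C.** *The graph of $\varphi$ is a closed Lagrangian subvariety of $T^*\mathbb A^{2n}$, isomorphic to $\mathbb A^{2n}$. No holonomic module has this graph as its constant arithmetic support with multiplicity one.*

Kontsevich [Ko, Conjecture 5] predicted such a module for every smooth Lagrangian with trivial first homology. Counterexamples to Kontsevich's conjecture are announced by Kanel-Belov and Fedorov [KF]; the point of Theorem C is that the Lagrangian is an affine space and a graph. Theorem C contradicts the main theorem of [Do] taken together with its corollary for Lagrangians with trivial Picard group. That corollary is the input to the description of the Morita autoequivalences of $A_n$ in [Do]. We do not contradict the description itself, since $\varphi$ is not invertible.

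Our results have limits. They do not decide Conjecture 1, or Castellan's question on isomorphisms for general conical symplectic singularities. They concern the natural correspondence $\Phi$, and do not exclude an unrelated abstract isomorphism of monoids.

In Section 2 we construct $\varphi$ (Theorem 2.4). The case $d=3$ is built on Alpöge's map, following Long's idea, and we claim no novelty for the existence of that endomorphism. We verify all the formulas needed. Section 3 proves Theorem B. In Section 4 we compare the two sides and deduce Theorems A and C.

## 2. The Poisson side

We first take $n=2$ and write $\mathcal P_2=\mathbb C[x,y,\xi,\eta]$, with symplectic form $\omega=dx\wedge d\xi+dy\wedge d\eta$.

### 2.1. Adapted coordinates

Define the polynomials
$$w=xy,\qquad c=x(2-3w),\qquad \tau=1+w+3w^2+\tfrac13(1-3w)x^2\eta+\tfrac12x^4\xi,$$
and the rational functions
$$T=\frac{\tau}{x},\qquad E=\frac1{x^4}\Big(\tfrac3{10}+\tfrac45w-\tfrac13x^2\eta\Big).$$
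The functions $x,c,T,E$ generate the field $\mathbb C(x,y,\xi,\eta)$, and $T$ has order $1$.

**Lemma 2.1.** *We have $\omega=2x^{-3}\,dx\wedge dT+dc\wedge dE$.*

*Proof.* Since $dc=(2-6w)\,dx-3x^2dy$, expanding gives
$$2x^{-3}T\,dx+E\,dc=\xi\,dx+\eta\,dy-d\Big(\frac{13}{15x^3}+\frac{9y}{10x^2}+\frac{6y^2}{5x}\Big).$$
Now apply $d$. ∎

Put $u=cT=(2-3w)\tau$. This is a polynomial, and $u\equiv2 \pmod x$. For $g\in u^2\,\mathbb Q[u]$, set
$$k=ug'-2g,\qquad J=\int_0^u kg''\,du,$$
and define
$$b=\frac2x-\frac{g'(u)}c,\qquad a=\frac12\Big(bT+\frac{g(u)}{c^2}\Big),\qquad D=E-\frac{k(u)}{xc^3}+\frac{J(u)}{2c^4}.\tag{2.1}$$

**Lemma 2.2.** *For every such $g$, we have $dc\wedge dD+da\wedge db=\omega$.*

*Proof.* Using $k'=ug''-g'$, we find
$$db=-\frac{2}{x^2}\,dx-g''\,dT-\frac{k'}{c^2}\,dc,\qquad 2\,da=T\,db+\frac2x\,dT+\frac k{c^3}\,dc.$$
Hence
$$da\wedge db=\frac2{x^3}\,dx\wedge dT+dc\wedge d\Big(\frac k{xc^3}-\frac J{2c^4}\Big).$$
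The claim follows from Lemma 2.1. ∎

### 2.2. The endomorphisms

It remains to choose $g$ so that the poles in (2.1) cancel.

**Proposition 2.3.** *For $d=3$ and for every $d\ge8$, there is a polynomial $g\in u^2\,\mathbb Q[u]$ of degree $d$ for which $a,b,D\in\mathcal P_2$.*

*Proof.* First take $g_0=u^3-2u^2$, with associated polynomials $k_0=u^3$ and $J_0=\frac65u^5-u^4$. Then
$$xb=2+4\tau-3(2-3w)\tau^2,\qquad x^2a=\tau+\tau^2-(2-3w)\tau^3.$$
Since $\tau\equiv1+w\pmod{x^2}$, these are divisible by $x$ and by $x^2$ respectively. Next, $x^4D=x^4E-h(\tau)$, where
$$h(\tau)=\tau^3+\tfrac12\tau^4-\tfrac35(2-3w)\tau^5.$$
We have
$$h(1+w)\equiv\tfrac3{10}+\tfrac45w+3w^2+9w^3\pmod{w^4},\qquad h_\tau(1+w)\equiv-(1+3w)\pmod{w^2},$$
$$(1+3w)(\tau-1-w)\equiv3w^2+9w^3+\tfrac13x^2\eta\pmod{x^4}.$$
Taylor's formula gives $h(\tau)\equiv x^4E\pmod{x^4}$. So $D$ is a polynomial, which settles the case $d=3$.

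For $d\ge8$, put $\delta=u^{d-5}(u-2)^5$ and $g=g_0+\kappa\delta$. Integration by parts gives
$$J(2)-J_0(2)=\tfrac32\kappa^2\int_0^2\delta'^2\,du-3\kappa\int_0^2(6u-4)\,\delta\,du.$$
The first integral is positive. By the beta integral, the second equals $\frac{8(d-7)}{d+2}\int_0^2\delta\,du$, which is nonzero. So there is a nonzero rational $\kappa$ with $J(2)=J_0(2)$.

With this choice, the following divisibilities hold in $\mathbb Q[u]$:
$$u(u-2)\mid\delta',\qquad u^2(u-2)^2\mid\delta-u\delta',\qquad u^3(u-2)^4\mid k-k_0,\qquad u^4(u-2)^4\mid J-J_0.$$
For the last one, note that $J-J_0$ vanishes at $0$ and at $2$, and that its derivative is divisible by $u^3(u-2)^3$.

Now $u/c=T$, and both $T(u-2)$ and $(u-2)/x$ are polynomials. Therefore replacing $g_0$ by $g$ changes each of $b$, $a$ and $D$ by a polynomial. ∎

**Theorem 2.4.** *For $g$ as in Proposition 2.3, the assignment*
$$\varphi:(x,y,\xi,\eta)\longmapsto(c,\,b,\,D,\,-a)$$
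*is a Poisson endomorphism of $\mathcal P_2$. It is generically $d$-to-one, and*
$$\operatorname{ord}c=0,\qquad \operatorname{ord}b=d-1,\qquad \operatorname{ord}a=d.$$

*Proof.* The map preserves $\omega$ by Lemma 2.2. The orders are read off from (2.1), which gives $a=T/x+(g-ug')/2c^2$.

By (2.1), the field $\mathbb C(x,c,T,E)$ is generated by $T$ over $\mathbb C(a,b,c,D)$. Moreover, $T$ is a root of $c^{-2}g(cT)+bT-2a$. This polynomial has degree $d$ in $T$, and it is irreducible because it is linear in $a$. ∎

For $n>2$, we extend $\varphi$ by the identity on the remaining variables.

## 3. The quantum side

In this section we prove Theorem B. Suppose, for contradiction, that $P,Q\in F[\partial_x]$ satisfy $[P,Q]\in K^\times$. Their orders $m,m'\ge2$ are assumed coprime.

### 3.1. Normal form and leading terms

Enlarge $F$ so that the leading coefficient of $P$ is an $m$-th power $f^m$, and put $\partial=f\partial_x$. Then $P$ is monic in $\partial$. After an automorphism of $F[\partial]$ that fixes $F$ and adds an element of $F$ to $\partial$, the coefficient of $\partial^{m-1}$ in $P$ is zero.

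In the ring of pseudo-differential operators $F((\partial^{-1}))$, let $\Lambda$ be the monic $m$-th root of $P$. Write $Q=\sum_{j\le m'}e_j\Lambda^j$ with $e_j\in F$. Let $j$ be the largest index with $e_j\notin K$. Then $[P,Q]$ has leading term $m\,\partial(e_j)\,\partial^{m-1+j}$. Hence $j=1-m$ and $\partial(e_j)\in K^\times$.

It follows that the leading coefficient of $Q$ is constant, and that there is $X\in F$ with $\partial X=1$. Thus $F$ is finite over $K(X)$ and $\partial=d/dX$. After rescaling $Q$, we have
$$P=\partial^m+\sum_{i=2}^mu_i\,\partial^{m-i},\qquad Q=\partial^{m'}+\sum_{i=1}^{m'}v_i\,\partial^{m'-i},\qquad u_i,v_i\in F.\tag{3.1}$$
We will show that the $u_i,v_i$ are rational functions of $X$, and then obtain a contradiction at $X=\infty$.

**Lemma 3.1.** *Let $\gamma\in\mathbb Q^\times$. Let $f,h\in K[z]$ be monic of degrees $m,m'$, and assume that $f$ has no term in $z^{m-1}$. If*
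$$X^{m\gamma}f(\xi X^{-\gamma})\quad\text{and}\quad X^{m'\gamma}h(\xi X^{-\gamma})$$
*Poisson commute, then $f=z^m$ and $h=z^{m'}$.*

*Proof.* Their bracket is $\gamma X^{(m+m'-1)\gamma-1}(m'f'h-mfh')$, so $f^{m'}=h^m$. By coprimality, every root of $f$ has multiplicity divisible by $m$. Hence $f=(z-z_0)^m$, and the missing term forces $z_0=0$. ∎

Fix a place of $F$ over a finite value of $X$, which we may take to be $0$. Expand the coefficients as Puiseux series in $X$, and let $\nu$ be the valuation with $\nu(X)=1$.

**Lemma 3.2.** *For all $i$, we have $\nu(u_i)\ge-i$ and $\nu(v_i)\ge-i$.*

*Proof.* Let $\gamma$ be the largest of the numbers $-\nu(u_i)/i$ and $-\nu(v_i)/i$, and suppose that $\gamma>1$. Give $X$ weight $-1$ and $\partial$ weight $\gamma$. Commutators lower the weight by $\gamma-1>0$, so the associated graded algebra is commutative, with the standard bracket.

If the bracket of the leading forms of $P$ and $Q$ were nonzero, it would be the leading form of $[P,Q]$. Its weight is $(m+m'-1)\gamma+1>0$, so this is impossible. By Lemma 3.1, applied with $-\gamma$, the leading forms are $\xi^m$ and $\xi^{m'}$. This contradicts the choice of $\gamma$. ∎

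### 3.2. Absence of branch points

Let $R=K[X^{\pm1}][\partial]$ and $s=X\partial$. Then $R=\bigoplus_{j\in\mathbb Z}X^jK[s]$, with the rule $f(s)X^j=X^jf(s+j)$.

Fix $\varepsilon\in\mathbb Q\setminus\mathbb Z$, and consider the $R$-bimodule $N=X^\varepsilon R$. For commuting elements $B,C\in R$, let $H(B,C)$ be the middle cohomology of the Koszul complex
$$N\longrightarrow N^2\longrightarrow N,\qquad Y\mapsto([B,Y],[C,Y]),\qquad (Y_1,Y_2)\mapsto[B,Y_2]-[C,Y_1].$$

**Proposition 3.3.** *Let $P_0=X^{-m}\alpha(s)$ and $Q_0=X^{-m'}\beta(s)$, where $\alpha,\beta$ are monic polynomials of degrees $m,m'$. If $P_0$ and $Q_0$ commute, then $H(P_0,Q_0)=0$.*

*Proof.* **Step 1: the roots are congruent modulo $\mathbb Z$.** Commutativity means that
$$\alpha(s-m')\beta(s)=\beta(s-m)\alpha(s).$$
Fix a class in $K/\mathbb Z$. Let $i$ and $i'$ be the numbers of roots of $\alpha$ and of $\beta$ in this class, counted with multiplicity. Summing the roots of each side that lie in the class gives $m'i=mi'$. By coprimality, $(i,i')$ is $(0,0)$ or $(m,m')$. So all the roots lie in a single class.

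A shift of $s$ by a constant defines compatible automorphisms of $R$ and $N$. We may therefore assume that all the roots are integers.

**Step 2: $P_0$ acts bijectively on $H(P_0,Q_0)$.** Let $\lambda$ and $\rho$ denote left and right multiplication by $P_0$ on $N$. For $j\in\varepsilon+\mathbb Z$,
$$\lambda(X^jf(s))=X^{j-m}\alpha(s+j)f(s),\qquad \rho(X^jf(s))=X^{j-m}f(s-m)\alpha(s).$$
So $\lambda$ is injective. On the homogeneous components of its cokernel, $\rho$ induces the maps
$$K[s]/(\alpha(s+j))\longrightarrow K[s]/(\alpha(s+j-m)),\qquad f(s)\longmapsto f(s-m)\alpha(s).$$
These are bijective, because $j\notin\mathbb Z$ makes $\alpha(s)$ coprime to $\alpha(s+j-m)$.

Thus the Koszul complex of $(\lambda,\rho)$ on $N$ is exact. The same then holds for $(\lambda,\operatorname{ad}P_0)$, and hence for $(\lambda,\operatorname{ad}P_0,\operatorname{ad}Q_0)$. This means that $\lambda$ is bijective on $H(P_0,Q_0)$. Note also that $\lambda=\rho$ on this space.

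**Step 3: $H(\partial^m,\partial^{m'})=0$.** Let $l$ and $r$ denote left and right multiplication by $\partial$. The cohomology is a $K[l,r]$-module killed by $l^m-r^m$ and by $l^{m'}-r^{m'}$. By coprimality, the common zeros of these two polynomials lie on the line $l=r$. So a power of $l-r$ kills the cohomology.

On the other hand, $l-r$ acts on $N$ by differentiating coefficients. Since $\varepsilon\notin\mathbb Z$, differentiation is bijective on $X^\varepsilon K[X^{\pm1}]$. So $l-r$ is bijective on $N$, and the cohomology vanishes.

**Step 4: comparison.** We work in the larger ring $\bigoplus_jX^jK(s)$. The element $P_0^{m'}Q_0^{-m}\in K(s)$ commutes with $P_0$, so it is a periodic rational function. It is therefore constant, and it equals $1$ because $\alpha$ and $\beta$ are monic.

Choose integers $i,i'$ with $im+i'm'=1$, and put $L=P_0^iQ_0^{i'}$. Then $P_0=L^m$ and $Q_0=L^{m'}$. We have $L=X^{-1}\ell(s)$, where $\ell$ has degree $1$ and is a quotient of monic polynomials with integer roots. Hence $\ell(s)/s=\psi(s)/\psi(s-1)$ for some $\psi\in K(s)^\times$. Equivalently, $L=\psi^{-1}\partial\,\psi$.

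For a positive multiple $k$ of $m$, the element
$$L^k=X^{-k}\,s(s-1)\cdots(s-k+1)\,\frac{\psi(s)}{\psi(s-k)}$$
lies in $R$. Take $k$ so large that the divisors of $\psi(s)$ and $\psi(s-k)$ have disjoint supports. Then the product $s(s-1)\cdots(s-k+1)$ must cancel the poles of $\psi(s)$, and also those of $1/\psi(s-k)$. Hence $U=\partial^k\psi$ and $V=\psi^{-1}\partial^k$ belong to $R$. They satisfy
$$UL=\partial U,\qquad LV=V\partial,\qquad VU=P_0^{2k/m}.$$
So the maps $Y\mapsto UYV$ and $Y\mapsto VYU$ induce
$$H(P_0,Q_0)\longrightarrow H(\partial^m,\partial^{m'})\longrightarrow H(P_0,Q_0).$$
The composite is $(\lambda\rho)^{2k/m}$. It is bijective by Step 2 and zero by Step 3. ∎

**Corollary 3.4.** *The coefficients $u_i,v_i$ in (3.1) lie in $K(X)$.*

*Proof.* Work at a place over $X=0$, and give $X^i\partial^j$ degree $i-j$. By Lemma 3.2 we can write
$$P=\sum_{\varepsilon\ge0}P_\varepsilon,\qquad Q=\sum_{\varepsilon\ge0}Q_\varepsilon,$$
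where $P_\varepsilon$ and $Q_\varepsilon$ are homogeneous of degrees $\varepsilon-m$ and $\varepsilon-m'$. The indices $\varepsilon$ are rational, with bounded denominators. The component of $[P,Q]$ in degree $-m-m'$ shows that $[P_0,Q_0]=0$. So Proposition 3.3 applies to $P_0,Q_0$.

Suppose that $(P_\varepsilon,Q_\varepsilon)\neq(0,0)$ for some $\varepsilon\notin\mathbb Z$, and take the least such $\varepsilon$. The component of $[P,Q]$ in degree $\varepsilon-m-m'$ gives
$$[P_0,Q_\varepsilon]-[Q_0,P_\varepsilon]=0.$$
By Proposition 3.3, there is $Y\in X^\varepsilon R$ with $P_\varepsilon=[P_0,Y]$ and $Q_\varepsilon=[Q_0,Y]$. In particular $Y\ne0$.

The leading coefficient of $Y$ has nonzero derivative, so $[P_0,Y]$ has order $m-1+\operatorname{ord}Y\ge m-1$. But $P_\varepsilon$ has order at most $m-2$ by (3.1), a contradiction.

So only integral powers of $X$ occur in the expansions. The same argument applies at every place over a finite value of $X$. The field generated over $K(X)$ by the $u_i,v_i$ is therefore unramified over the affine line, and so equals $K(X)$. ∎

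### 3.3. Proof of Theorem B

Expand the rational functions $u_i,v_i$ at $X=\infty$. Let $\gamma$ be the largest of the numbers $\deg u_i/i$ and $\deg v_i/i$.

If $\gamma\le0$, then all the coefficients are regular at infinity, and their derivatives vanish there. So every coefficient of $[P,Q]$ vanishes at infinity, which is false. Hence $\gamma>0$. Since the degrees are integers,
$$\gamma\ge\frac1{\max(m,m')}>\frac1{m+m'-1},$$
where the second inequality uses $m,m'\ge2$.

Give $X$ weight $1$ and $\partial$ weight $\gamma$. The bracket of the leading forms of $P$ and $Q$ has weight $(m+m'-1)\gamma-1>0$, so it must vanish. By Lemma 3.1, the leading forms are $\xi^m$ and $\xi^{m'}$. This contradicts the choice of $\gamma$. ∎

## 4. Comparison of the two sides

### 4.1. Principal symbols

**Proposition 4.1.** *Let $M\subset A_n$ be a nonzero left ideal. Let $C_1,\dots,C_{n-1}\in\mathcal E(M)$ have as symbols algebraically independent polynomials $c_1,\dots,c_{n-1}\in\mathbb C[x_1,\dots,x_n]$. Suppose that $P,Q\in\mathcal E(M)$ commute with all the $C_j$, and that $[P,Q]$ is a nonzero polynomial in the $C_j$. Then the orders of $P$ and $Q$ cannot be coprime and both at least $2$.*

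*Proof.* Let $F_0=\mathbb C(x_1,\dots,x_n)$, and let $\mathcal D=F_0A_n$ be its ring of differential operators. The left ideal $F_0M$ of $\mathcal D$ is stable under right multiplication by $\mathcal E(M)$.

Choose a nonzero element $v\in F_0M$ of least order. The element $vC_j-c_jv$ lies in $F_0M$ and has smaller order than $v$, so it is zero. Thus $vC_jv^{-1}=c_j$. Conjugation preserves symbols, so we may replace $P$ and $Q$ by $vPv^{-1}$ and $vQv^{-1}$.

Now $P$ and $Q$ commute with the $c_j$. They act by right multiplication on the left $\mathcal D$-module $M'=F_0Mv^{-1}$. This module contains $1$, and hence contains $P$ and $Q$. It has no nonzero element of negative order.

Complete the $c_j$ to a transcendence basis $x,c_1,\dots,c_{n-1}$ of $F_0$. Let $\partial_x$ be the corresponding partial derivative. We claim that every nonzero $f\in M'$ commuting with the $c_j$ lies in $F_0[\partial_x]$.

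Indeed, $\sigma(f)$ Poisson commutes with the $c_j$, so it does not depend on their conjugate momenta. Being homogeneous, it equals $\sigma(e\,\partial_x^k)$ for some $e\in F_0$, where $k=\operatorname{ord}f\geq0$. The difference $f-e\,\partial_x^k$ lies in $M'$, commutes with the $c_j$, and has smaller order. The claim follows by induction.

Thus $P,Q\in F_0[\partial_x]$, and $[P,Q]$ is a nonzero element of $\mathbb C[c_1,\dots,c_{n-1}]$. Now apply Theorem B, with $K$ the algebraic closure of $\mathbb C(c_1,\dots,c_{n-1})$ and $F=KF_0$. ∎

*Proof of Theorem A, parts (1) and (2).* Let $\varphi$ be the endomorphism of Section 2, with $x=x_1$ and $y=x_2$. Suppose that $\theta:A_n\to\mathcal E(M)$ has the symbols of $\varphi$.

The elements $\theta(x_1),\theta(x_3),\dots,\theta(x_n)$ have symbols $c,x_3,\dots,x_n$, which are algebraically independent. They commute with $P=\theta(\partial_2)$ and $Q=\theta(x_2)$, and $[P,Q]=1$. By Theorem 2.4, the orders of $P$ and $Q$ are $d$ and $d-1$. This contradicts Proposition 4.1. Part (1) is the case $M=A_n$. ∎

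### 4.2. Reduction modulo primes

Let $\Bbbk$ be an algebraically closed field of characteristic $p$. The algebra $A_n(\Bbbk)$ is Azumaya over its centre $Z=\Bbbk[x_i^p,\partial_i^p]$, and every endomorphism $\theta$ preserves $Z$ [Ts, BK2]. So for each generator $z$ there is a unique $f_z\in\Bbbk[x_i,\xi_i]$ such that
$$\theta(z)^p=f_z^{(p)}(x^p,\partial^p),\tag{4.1}$$
where $f_z^{(p)}$ is obtained from $f_z$ by raising its coefficients to the $p$-th power. Taking leading terms in (4.1) shows that
$$\sigma(\theta(z))=\sigma(f_z),\tag{4.2}$$
and that $\theta(z)$ and $f_z$ have the same total degree.

Identify $\mathbb C$ with a nonprincipal ultraproduct of the fields $\overline{\mathbb F}_p$. An endomorphism $\theta$ of $A_n$ is then represented by a family of endomorphisms $\theta_p$ of bounded degree. The associated polynomials $f_z$ define a Poisson endomorphism of $\mathcal P_n$ [Ts, BK2]. This is $\Phi(\theta)$. What follows holds for every choice of the identification.

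*End of the proof of Theorem A.* By (4.2), $\theta$ has the symbols of $\Phi(\theta)$. So (3) follows from (1).

Injectivity is standard. Suppose that $\theta_p$ and $\theta_p'$ restrict to the same map $\phi$ on $Z$. Each induces a homomorphism $\phi^*A_n(\Bbbk)\to A_n(\Bbbk)$ between Azumaya $Z$-algebras of equal rank, hence an isomorphism. So $\theta_p$ and $\theta'_p$ differ by an automorphism that is trivial on $Z$. Such an automorphism is the identity by [BK1, Lemma 4]. ∎

**Corollary 4.2.** *For all but finitely many primes $p$, no endomorphism of $A_n(\overline{\mathbb F}_p)$ induces $\varphi$ on the centre.*

*Proof.* Such endomorphisms have bounded total degree by (4.1). If they existed for infinitely many $p$, an ultraproduct of them would contradict Theorem A(1). ∎

### 4.3. Holonomic modules

We regard $A_n$-bimodules as modules over $A_n\otimes A_n^{\mathrm{op}}\cong A_{2n}$. Under the corresponding identification of phase spaces, the graph $\Gamma_\varphi\cong\mathbb A^{2n}$ is a closed Lagrangian subvariety of $T^*\mathbb A^{2n}$.

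**Definition 4.3** ([Ko, Do]). Let $\mathcal M$ be a holonomic $A_{2n}$-module, with a model over a finitely generated subring $S\subset\mathbb C$. For a homomorphism from $S$ to an algebraically closed field $\Bbbk$ of characteristic $p$, view $\mathcal M_\Bbbk$ as a module over the centre of $A_{2n}(\Bbbk)$. We say that $\mathcal M$ has *constant arithmetic support $L$ with multiplicity one* if, after localizing $S$, every $\mathcal M_\Bbbk$ has as its support the Frobenius twist of $L$, and has length $p^{2n}$ at the generic point.

*Proof of Theorem C.* Suppose that $\mathcal M$ has constant arithmetic support $\Gamma_\varphi$ with multiplicity one. For a generator $z$ of $A_n$, write $z'$ for its right action and $f_z$ for the corresponding component of $\varphi$. Then
$$z'^{\,p}-f_z^{(p)}(x^p,\partial^p)\quad\text{acts nilpotently on }\mathcal M_\Bbbk.\tag{4.3}$$

Filter the left copy of $A_n$ by order, and give $z'$ the weight $\operatorname{ord}f_z$. All the weights are nonnegative, and each conjugate pair has positive total weight. So the associated graded algebra is a commutative polynomial ring. Choose a good filtration on $\mathcal M$. By generic freeness, we may assume that passing to $\operatorname{gr}\mathcal M$ commutes with reduction modulo $p$.

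The leading form of the element in (4.3) is $(z'-\sigma(f_z))^p$. So $z'-\sigma(f_z)$ vanishes on the support of $\operatorname{gr}\mathcal M$ in every reduction, and hence in characteristic zero. Therefore $\operatorname{gr}\mathcal M$ is finitely generated over the left copy of $\mathcal P_n$, and $\mathcal M$ is a finitely generated left $A_n$-module.

The rank of this left module equals the rank of $\operatorname{gr}\mathcal M$, so it is unchanged by general reduction. The graph projects isomorphically onto the first factor, so $\mathcal M_\Bbbk$ has rank $p^{2n}$ over the left copy of $Z$. So does $A_n(\Bbbk)$. Hence $\mathcal M$ has rank one.

The quotient of $\mathcal M$ by its left torsion submodule is therefore isomorphic to a nonzero left ideal $M$. The right action gives a homomorphism $\theta:A_n\to\mathcal E(M)$. We may assume that the inclusion $M\subset A_n$ stays injective under reduction. Then, by (4.3), the element $\theta(z)^p-f_z^{(p)}(x^p,\partial^p)$ is nilpotent in the skew field $\operatorname{Frac}A_n(\Bbbk)$, so it is zero.

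Taking symbols gives $\sigma(\theta(z))=\sigma(f_z)$ in every general reduction, and hence over $\mathbb C$. This contradicts Theorem A(2). ∎

### 4.4. A singular example

Give $x,y,\xi,\eta$ the weights $1,-1,-4,-2$. Then $w$, $\tau$ and $u$ have weight $0$, and $\varphi$ preserves the weights. Reducing the weights modulo $3$ defines a symplectic action of $G=\mathbb Z/3\mathbb Z$ on $\mathbb C^4$, which is free outside the origin. So $\varphi$ descends to the isolated symplectic singularity $\mathbb C^4/G$, which is quantized by $A_2^G$.

**Corollary 4.4.** *No endomorphism $\theta$ of $A_2^G$ sends $x^3$, $xy$ and $x^2\partial_y$ to operators with the same principal symbols as $\varphi(x^3)$, $\varphi(xy)$ and $\varphi(x^2\eta)$.*

*Proof.* Otherwise, take $C_1=\theta(x^3)$, $P=\theta(x^2\partial_y)$ and $Q=\theta(xy)$. Then $C_1$ has symbol $c^3$ and commutes with $P$ and $Q$, and $[P,Q]=C_1$. The orders of $P$ and $Q$ are $d$ and $d-1$. This contradicts Proposition 4.1. ∎

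### Final remarks

Formal deformation theory does not see the obstruction. Since $H^2_{dR}(\mathbb A^{2n})=0$, every Poisson endomorphism lifts to the $\hbar$-adically completed Weyl algebra.

The obstruction also occurs arbitrarily close to linear maps. View $\varphi$ as a map of affine space and put $\varphi_t(z)=t^{-1}(\varphi(tz)-\varphi(0))$. This family is polynomial in $t$, and $\varphi_0$ is linear. For $t\ne0$, the components of $\varphi_t$ have the same orders as those of $\varphi$, so Proposition 4.1 shows that $\varphi_t$ is not in the image of $\Phi$. A proof that $\Phi$ is surjective on automorphisms must therefore use invertibility, beyond the existence of formal lifts and of a degeneration to a linear map.

We have not excluded that $\varphi$ is the limit, as $\hbar\to0$, of an algebraic family of endomorphisms whose components have larger orders than those of $\varphi$. It would be interesting to decide this, and to describe the image of $\Phi$ geometrically.
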